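\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\II}{\mathrm{II}}
\newcommand{\n}{\mathbf n}
\newcommand{\te}{\mathfrak t}
\newcommand{\rest}{\,\llcorner\,}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Partial Localization under Frustration]{Partial Localization under Frustration:\\ Bilayers, Micelles, and the Helfrich Functional}
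\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lipid whose head and tail occupy different volumes prefers a curved monolayer, and the two leaflets of a bilayer cannot both satisfy this preference. We study this \emph{frustration} in the mesoscale model of Peletier and R\"oger, with head-to-tail volume ratio $r$.

We prove, in every dimension and among all competitors, that the flat bilayer has the least energy per unit mass for all $r$ in an open interval around $1$. The excess energy controls the bending energy and the edge length of a mid-surface. In the zero-thickness limit it yields a Helfrich energy whose two moduli are explicit functions of $r$. The main tool is a nonsmooth version of Weyl's tube formula.

In three dimensions the bilayer regime ends on both sides, and for $r\ge 9+6\sqrt3$ the ground states are exactly the spherical micelles. For $r=1$ we also identify the limit of the $p$-Wasserstein model, $1<p<\infty$.
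\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the energy
\begin{equation}\label{def:F}
\F_\eps(u,v):=\eps\int|\nabla u|+\frac{2}{(1+r)\eps}\,d_1(u,v),
\end{equation}
where $d_1$ is the Monge--Kantorovich distance. It is defined on the set $\K_\eps$ of compactly supported pairs on $\R^n$, $n\ge2$, with
\[
u\in BV\big(\R^n;\{0,\tfrac1\eps\}\big),\quad v\in L^1\big(\R^n;\{0,\tfrac1{r\eps}\}\big),\quad \int u=\int v=M,\quad uv=0 .
\]
The densities $u$ and $v$ describe the tails and the heads of lipids, and a head occupies $r$ times the volume of a tail. The factor $2/(1+r)$ is a normalization; any other positive factor reduces to it by scaling. For $r=1$ this is the model of Peletier and R\"oger \cite{PR}.

\subsection{Lipid shape and frustration}
The classical theory of self-assembly \cite{IMN} explains the shape of an aggregate by the shape of its molecules. Balanced lipids form bilayers, and larger heads lead to cylindrical and then spherical micelles. This explanation rests on a comparison of a few candidate geometries.

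If heads and tails are not exactly balanced, a monolayer lowers its energy by bending. The leaflets of a bilayer bend in opposite senses, so one of them loses what the other gains (see e.g.\ \cite{AGL}). The lipids could try to escape this frustration through pores, rims, junctions or fine corrugations. To explain why bilayers occur for a whole range of lipids, one has to exclude all such structures.

\subsection{From the mesoscale to the macroscale}
For $r=1$ and $n=2$ it is shown in \cite{PR} that $\F_\eps\ge 2M$, where $2$ is the energy per unit mass of a flat bilayer, and that
\[
\G_\eps:=\eps^{-2}(\F_\eps-2M)
\]
Gamma-converges to the elastica functional. Lussardi, Peletier and R\"oger \cite{LPR} extended the lower estimate and the recovery sequence to $n=3$, and conjectured compactness and a lim-inf estimate with a Helfrich energy \cite{Hel}. A reduced surface--director model is treated in \cite{LR}, and a two-phase version in \cite{FR}.

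The lower estimates in \cite{PR,LPR} hold separately on each transport ray. This is possible only because for $r=1$ a flat monolayer is already optimal. For every $r\ne1$ the ray-wise inequality is false.

Unequal heads and tails have been studied in related copolymer models. Glasner \cite{Gla} used matched asymptotics. Du, Scott and Xu \cite{DSX} combined expansions for radial candidates with simulations, to predict the preferred shapes and the bending moduli. We know of no earlier proof, in these models or in \eqref{def:F}, that frustrated bilayers are optimal among all configurations.

\subsection{The main result: bilayers as ground states}
We prove that there is $\delta>0$ such that for $|r-1|\le\delta$:
\begin{enumerate}
\item $\F_\eps\ge 2M$ for every $\eps$ and every configuration;
\item every configuration has a mid-surface whose edges cost at least order $\eps$ per unit length, and whose curvature costs at least order $\eps^2$;
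\item sequences with bounded $\G_\eps$ concentrate on generalized closed surfaces, with the sharp lower bound
\[
\int\Big(\frac r2H^2-\frac{r^2+3r-3}{3}K\Big).
\]
\end{enumerate}
Some restriction on $r$ is necessary. For $n=3$ the first statement fails if $r<0.79$ or $r>16/9$, and for large $r$ we prove that micelles are optimal.

The results also address three questions raised in \cite[\S\S9.6--9.7]{PR}: the dependence of the moduli on molecular parameters, the scale of the penalty for fracture, and the limit when $d_1$ is replaced by $d_p$.

\subsection{Strategy of the analysis and overview of the paper}
We take the parametrization by rays and the mass coordinates from \cite{PR,LPR}. For $r\neq1$ they leave a term linear in the curvature, which has no sign and is formally of order $1/\eps$ in $\G_\eps$. The new step is to show that this term cancels globally up to \emph{third} order. For smooth tubes such a cancellation is Weyl's observation \cite{Weyl} that the volume of a tube contains no odd terms in the curvature.

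Section~\ref{sec:heur} compares simple shapes. Sections~\ref{sec:def} and~\ref{sec:main} contain definitions and results, and Section~\ref{sec:mtp} recalls the transport problem. After a guide in Section~\ref{sec:over}, the lower and upper bounds are proved in Sections~\ref{sec:low} and~\ref{sec:up}. Section~\ref{sec:other} treats micelles and $d_p$, and Section~\ref{sec:disc} is a discussion.

\begin{center}\small
\textbf{Summary of notation}\\[1mm]
\begin{tabular}{lll}
$A$, $\E$ & tail region and excess energy at $\eps=1$ & \eqref{eq:scale}\\
$\theta$, $\kappa$ & ray direction and its derivative & Prop.~\ref{prop:rays}\\
$S$, $\sigma$, $j$, $\ell$, $h$, $m$, $w$ & fronts of needles, and needle data & \S\ref{ss:par}\\
$\xi$, $S_0$, $\D_0$, $\D$, $\Theta$ & strain, good fronts, defect measures, extension of $\theta$ & \S\ref{ss:needle}\\
$\Sigma$, $d$, $\Sigma'$, $\mathbf T$, $S_1$, $S_2$ & mid-surface and related objects & \S\ref{ss:mid}
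\end{tabular}
\end{center}

\section{Heuristics: sheets, cylinders, and balls}\label{sec:heur}

Let $\eps=1$. Put the tails in $B^k_\rho\times\R^{n-k}$ and the heads in the surrounding shell, of outer radius $(1+r)^{1/k}\rho$. Radial transport gives the energy per unit mass
\[
\frac k\rho+\frac{2k\rho}{(k+1)r}\big((1+r)^{1/k}-1\big).
\]
The minimum $e_k$ is attained at $\rho=2k/e_k$, and
\begin{equation}\label{eq:ek}
e_k^2=\frac{8k^2}{(k+1)r}\big((1+r)^{1/k}-1\big).
\end{equation}
Thus the bilayer has $e_1=2$ and thickness $2$, and $e_2<2$ exactly when $r>16/9$. Long finite pieces of these structures are admissible and approach the value $e_k$. Comparisons of this kind are standard \cite{IMN,DSX}.

A single monolayer of small mean curvature $H$ has optimal energy per unit mass $2+\frac{1-r}3H$, to first order (Lemma~\ref{lem:needle}). For $r\ne1$ this can be less than $2$. The optimality of bilayers must therefore come from the way in which monolayers fit together.

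\section{Wasserstein distances, curvature varifolds, and a bending energy}\label{sec:def}

For $p\ge1$ let $d_p(u,v)^p=\min\int|x-y|^p\,d\Gamma$, where $\Gamma$ ranges over the measures with marginals $u$ and $v$.

For a symmetric matrix $X$ write $H=\tr X$ and $K=\frac12(H^2-|X|^2)$, and set
\[
\beta:=\frac{r^2+3r-3}6,\qquad Q(X):=\frac r4H^2-\beta K=\Big(\frac r4-\frac\beta2\Big)H^2+\frac\beta2|X|^2 .
\]
This form is uniformly positive definite for $|r-1|\le 1/10$.

Our limit objects are integral $(n-1)$-dimensional curvature varifolds $V$ without boundary, in the sense of Hutchinson \cite{Hut}. We denote the weight measure by $\mu_V$. We write the second fundamental form as a symmetric matrix $\II(x,\n)$, which is odd in the unit normal $\n$ and satisfies $\II\,\n=0$. On a smooth hypersurface $\II=D\n$. The limit energy is
\[
\W_r(V):=2\int Q(\II)\,dV=\int\Big(\frac r2H^2-\frac{r^2+3r-3}3K\Big)d\mu_V .
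\]
We use the following case of Mantegazza's compactness theorem.

\begin{theorem}[\cite{Man}]\label{thm:man}
Let $\Sigma_k$ be compact smooth hypersurfaces with boundary in a fixed ball. Suppose that their areas and $\int_{\Sigma_k}|\II|^2$ are bounded and that $\Ha^{n-2}(\partial\Sigma_k)\to0$. Then a subsequence converges to an integral curvature varifold $V$ without boundary, with $\II\in L^2$. Moreover $\int_{\Sigma_k}\II:\Phi\to\int\II:\Phi\,dV$ for every continuous matrix field $\Phi(x,\n)$ that is odd in $\n$.
\end{theorem}

\section{Main results}\label{sec:main}

\begin{theorem}[Optimality and rigidity of bilayers]\label{thm:A}
There are $\delta>0$ and $C$, depending only on $n$, with the following property. If $|r-1|\le\delta$, $\eps,M>0$ and $(u,v)\in\K_\eps$, then
\[
\Lambda:=\F_\eps(u,v)-2M\ \ge\ 0 .
\]
Moreover, there is a compact smooth hypersurface $\Sigma_\eps$ with boundary, possibly empty, whose normal segments $\{y+t\n:|t|<\eps\}$ are disjoint. If $\mathbf T_\eps$ is their union, then
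\[
\eps\,\Ha^{n-2}(\partial\Sigma_\eps)+\eps^2\!\int_{\Sigma_\eps}|\II|^2\le C\Lambda,\qquad
\big\|u-\eps^{-1}1_{\mathbf T_\eps}\big\|_{L^1}\le C\big(\sqrt{M\Lambda}+\Lambda\big).
\]
\end{theorem}

\begin{theorem}[The Helfrich limit]\label{thm:B}
Fix $M>0$.
\begin{enumerate}
\item Let $|r-1|\le\delta$ and $\eps\to0$. Let $(u_\eps,v_\eps)\in\K_\eps$ have bounded $\G_\eps$, with $u_\eps$ supported in a fixed ball. Then along a subsequence $u_\eps$ and $v_\eps$ converge as measures to $2\mu_V$, where $V$ is an integral curvature varifold without boundary, $2\mu_V(\R^n)=M$, and
\[
\W_r(V)\le\liminf\G_\eps(u_\eps,v_\eps).
\]
\item Let $r>0$, and let $\Sigma$ be a smooth closed embedded hypersurface of area $M/2$. Then there are $(u_\eps,v_\eps)\in\K_\eps$, supported in a fixed ball, with $u_\eps\to2\Ha^{n-1}\rest\Sigma$ and $\limsup\G_\eps(u_\eps,v_\eps)\le\W_r(\Sigma)$.
\end{enumerate}
\end{theorem}

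So for $|r-1|\le\delta$ the Gamma-limit of $\G_\eps$ at every smooth closed embedded hypersurface is $\W_r$. For $r=1$, $n=3$ this is the energy predicted in \cite{LPR}.

\begin{theorem}[Other shapes]\label{thm:C}
Let $n=3$, and let $\mathfrak e(r)$ be the infimum of $\F_\eps/M$ over all masses and all configurations.
\begin{enumerate}
\item If $r<\frac12(\sqrt{21}-3)$ or $r>\frac{16}9$, then $\mathfrak e(r)<2$.
\item If $r\ge9+6\sqrt3$, then $\mathfrak e(r)=e_3$. The infimum is attained exactly by the finite disjoint unions of micelles, each a ball of tails of radius $6\eps/e_3$ surrounded by a concentric shell of heads of the same mass.
\end{enumerate}
\end{theorem}

\begin{theorem}[Other springs]\label{thm:D}
Let $r=1$ and $1<p<\infty$. Both parts of Theorem~\ref{thm:B} hold when $\G_\eps$ and $\W_r$ are replaced by
\[
\frac1{\eps^2}\Big(\eps\int|\nabla u|+\frac{d_p(u,v)^p}{p\,\eps^p}-\frac{p+1}pM\Big)\quad\text{and}\quad\int\Big(\frac{p+5}{12}H^2-\frac13K\Big)d\mu_V .
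\]
\end{theorem}

\begin{remark}
The order $\eps$ for edges in Theorem~\ref{thm:A} is sharp: a flat disc of bilayer has $\Lambda\le2\eps\Ha^{n-2}(\text{rim})$. The theorem gives the edge and bending terms of the development conjectured in \cite[(1.6)]{PR}, up to constants, for the mid-surface of the configuration itself. The edge term cannot be evaluated on the weak limit instead. For $n=2$, a row of circular bilayers of radius about $\eps^{1/4}$ converges to an open segment, while $\Lambda=O(\eps^{3/2})$ by the computation in Section~\ref{sec:up}.
\end{remark}

\section{The Mass Transport Problem}\label{sec:mtp}

We work at unit scale. Given $(u_\eps,v_\eps)\in\K_\eps$, put $u=\eps u_\eps(\eps\,\cdot)=1_A$, $v=\eps v_\eps(\eps\,\cdot)$ and $\lambda=2/(1+r)$. Then
\begin{equation}\label{eq:scale}
\E:=P(A)+\lambda d_1(u,v)-2|A|=\eps^{3-n}\G_\eps(u_\eps,v_\eps),\qquad |A|=\eps^{1-n}M .
\end{equation}
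Here $P$ is the perimeter, and $\nu$ will denote the outer normal on the reduced boundary $\partial^*A$.

Let $\phi$ be a $1$-Lipschitz function with $d_1(u,v)=\int\phi\,(u-v)$. A \emph{ray} is a maximal segment along which $\phi$ decreases at unit rate. We denote its direction by $\theta$, and the union of the relative interiors of the rays by $T$. The following facts are standard; see \cite{CFM,FM,Kla}, and \cite[\S7.1]{PR}, \cite[\S3]{LPR} for the present setting.

\begin{proposition}\label{prop:rays}\
\begin{enumerate}
\item An interior point of a ray lies on no other ray. On the set of points at distance at least $a$ from both ends of their ray, $\theta$ is $C/a$-Lipschitz. This holds for any $1$-Lipschitz $\phi$.
\item $T$ contains almost all of $\{u+v>0\}$. Lebesgue measure on $T$ disintegrates as $J\,dt\,d\pi$, where $\pi$ is a measure on the rays and $J>0$. On almost every ray there are symmetric matrices $\kappa(x)$ with $\kappa\theta=0$, which agree almost everywhere with the approximate differential of $\theta$. For interior points $x$ and $x+t\theta$, the matrix $I+t\kappa(x)$ is positive definite and
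\[
J(x+t\theta)=J(x)\det(I+t\kappa(x)),\qquad\kappa(x+t\theta)=\kappa(x)(I+t\kappa(x))^{-1}.
\]
\item On almost every ray, $\varsigma(t):=\int_{-\infty}^t(u-v)J$ is nonnegative and vanishes at the forward end. Moreover $d_1(u,v)=\iint\varsigma\,dt\,d\pi$.
\end{enumerate}
\end{proposition}

By (1), the rays can be straightened piece by piece by countably many bi-Lipschitz maps: extend $\theta$ from a transversal hyperplane to a Lipschitz field, and follow the resulting lines for a short time. Such maps preserve finite perimeter. The slicing theory of $BV$ functions \cite[\S3.11]{AFP} and the area formula therefore give the following.

Inside almost every ray, $A$ is a locally finite union of intervals. Their interior endpoints are the points of $\partial^*A$ on the ray, and $\theta\cdot\nu>0$ at the forward endpoints. For $g\ge0$,
\begin{equation}\label{eq:slice}
\int_{T\cap\partial^*A}g\,|\theta\cdot\nu|\,d\Ha^{n-1}=\int\sum_{z\in\partial^*A\,\cap\,\text{ray}}g(z)J(z)\,d\pi .
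\end{equation}
We discard the exceptional rays.

\section{Overview of the proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:over}

We cut $A$ into segments of rays, called needles. On a nearly ideal needle the excess energy has the form
\[
\text{positive quadratic form}\ +\ \tfrac{1-r}3N,
\]
where $N$ is the mean curvature at the back end of the needle. All other needles have a definite positive excess. The positive terms define a defect measure $\D$.

Where $\D$ is small, $A$ is quantitatively close to a flat bilayer, and we construct a smooth mid-surface. As in the derivation of plate theories \cite{FJM}, this is done on patches whose size is comparable to the thickness.

Finally we integrate a suitable function of the distance to the mid-surface in two ways. In normal coordinates the integral nearly vanishes, by Weyl's cancellation. In needle coordinates it equals $-\int N$, up to cubic errors. A quadratic error would suffice for Theorem~\ref{thm:A}; the cubic one shows that the moduli are not affected.

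\section{Proof of the lower bounds}\label{sec:low}

\subsection{Parametrization by rays}\label{ss:par}
A \emph{needle} is a maximal interval $\{z+t\theta:-\ell<t<0\}$ of $A$ on a ray. Its \emph{front} $z$ is interior to the ray, because $\varsigma>0$ there. Let $S\subset\partial^*A$ be the set of fronts. We put
\[
\sigma:=(\theta\cdot\nu)\,\Ha^{n-1}\rest S,\qquad j(t):=\det(I+t\kappa(z)),\qquad m:=\int_{-\ell}^0j\,dt .
\]
By \eqref{eq:slice},
\begin{equation}\label{eq:trafo}
\int_Ag\,dx=\int_S\int_{-\ell}^0g(z+t\theta)\,j(t)\,dt\,d\sigma(z).
\end{equation}
The cheapest position for the heads of a needle is directly ahead of it. Accordingly we define $h$ and $w$ by
\[
\int_0^hj\,dt=rm,\qquad w:=\int_{-\ell}^0|t|\,j\,dt+\frac1r\int_0^ht\,j\,dt .
\]

\begin{lemma}\label{lem:slack}
The ray through $z\in S$ is long enough for $h$ to be defined. Moreover $\mathcal R:=d_1(u,v)-\int_Sw\,d\sigma\ge0$, and for Lipschitz $g$,
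\[
\Big|\int gv-\frac1r\int_S\int_0^hg(z+t\theta)\,j\,dt\,d\sigma\Big|\le\Lip(g)\,\mathcal R .
\]
\end{lemma}

\begin{proof}
Fix a ray. For its $i$-th needle, let $\varsigma_i$ vanish before the needle, have slope $J$ on it, and then have slope $-J/r$ until it reaches zero, where it stays.

Consider finitely many needles. Wherever $\sum\varsigma_i>0$ we have $(\sum\varsigma_i)'\le(u-v)J=\varsigma'$. Indeed, the left side is at most $J$ on these needles and at most $-J/r$ elsewhere. Since $\varsigma\ge0$, it follows that $\sum\varsigma_i\le\varsigma$, and the same holds for the sum over all needles.

In particular each $\varsigma_i$ returns to zero by the end of the ray, which is the first claim. Since $\int\varsigma_i\,dt=J(z_i)w(z_i)$, we have $\mathcal R=\iint(\varsigma-\sum\varsigma_i)\,dt\,d\pi\ge0$. The last claim follows by integrating $g\,(\varsigma-\sum\varsigma_i)'$ by parts.
\end{proof}

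We thus have the identities
\begin{equation}\label{eq:id}
P(A)+\lambda d_1=\big(P(A)-\sigma(S)\big)+\int_S(1+\lambda w)\,d\sigma+\lambda\mathcal R,\qquad|A|=\int_Sm\,d\sigma .
\end{equation}

\subsection{Estimate on a single needle}\label{ss:needle}
Let $s=\int_0^tj$ be the mass coordinate, with inverse $t=\te(s)$ on $(-m,rm)$. Then
\begin{equation}\label{eq:w}
w=\int_0^m\big(\te(rs)-\te(-s)\big)ds=\int_0^m\int_{-s}^{rs}\frac{ds'}{j(\te(s'))}\,ds .
\end{equation}
Let $H$ and $K$ refer to $\kappa=\kappa(z)$, and define
\begin{gather*}
e:=1+\lambda w-2m,\qquad\xi:=(\kappa,m-1),\qquad N:=j'(-\ell),\\
q:=\Big(m-1+\frac{1-r}2H\Big)^2+Q(\kappa).
\end{gather*}

\begin{lemma}\label{lem:needle}\
\begin{enumerate}
\item As $\xi\to0$ we have $e=\frac{1-r}3N+q+O(|\xi|^3)$, locally uniformly in $r>0$.
\item For each $\eta_0\in(0,\frac1{10})$ there is $c>0$ such that $e\ge c(1+m)$ whenever $|\xi|>\eta_0$ and $|r-1|\le c$.
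\end{enumerate}
\end{lemma}

\begin{proof}
(1) From $j=1+Ht+Kt^2+O(|\kappa|^3)$ we obtain
\begin{equation}\label{eq:te}
\te(s)=s-\tfrac12Hs^2+\big(\tfrac12H^2-\tfrac13K\big)s^3+O(|\kappa|^3).
\end{equation}
By \eqref{eq:w},
\[
e=(m-1)^2+\tfrac{1-r}3Hm^3+(r^2-r+1)\big(\tfrac14H^2-\tfrac16K\big)m^4+O(|\xi|^3).
\]
Since $N=H-2K+O(|\xi|^3)$, the claim follows by completing the square.

(2) Write $\kappa_t=\kappa(I+t\kappa)^{-1}$. Then $j'=j\tr\kappa_t$ and $(\tr\kappa_t)'=-|\kappa_t|^2$. So $j$ is concave as a function of $s$, and
\[
\frac{d^2}{ds^2}\frac1j=\frac{|\kappa_t|^2+2(\tr\kappa_t)^2}{j^3}\ge0 .
\]
Restrict the inner integral in \eqref{eq:w} to $|s'|<\bar rs$, where $\bar r=\min\{1,r\}$. Convexity gives $w\ge\bar rm^2$, so $e\ge(1-m)^2-|r-1|m^2$. This settles the case $|m-1|\ge\eta_0/2$.

Otherwise $|\kappa|\ge\eta_0/2$. As a function of $s$, $j$ is positive and concave on $(-\frac12,\frac12)$, so $j\le2$ there. Hence $\ell,h\ge\frac14$, and the eigenvalues of $\kappa$ lie in $[-4,4]$. For $|t|\le\frac18$ we then have $2^{1-n}\le j\le2$ and $|\kappa_t|\ge\frac23|\kappa|$. The second derivative above is therefore at least $c|\kappa|^2$ on a fixed interval around $s=0$. Thus $w\ge\bar rm^2+c\eta_0^2$, and the claim follows.
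\end{proof}

For $|r-1|\le\frac1{10}$ we have $q\ge c_1|\xi|^2$. Fix $\eta_0=\eta_0(n)$ so small that, if $|\xi|\le\eta_0$ and $|r-1|\le\eta_0$, then
\begin{itemize}
\item the error in Lemma~\ref{lem:needle}(1) is at most $q/4$;
\item $|\ell-1|\le\frac1{100}$ and $|h-1|\le\frac1{100}$;
\item the eigenvalues of $\kappa$ are at most $\frac1{10}$ in modulus, and $\frac12\le j\le2$ on $[-2,2]$.
\end{itemize}
We assume $|r-1|\le\eta_0$ in the rest of this section.

Call a needle \emph{good} if $|\xi|\le\eta_0$. Let $S_0$ be the set of good fronts and $A_0$ the union of the good needles. Define the nonnegative \emph{defect measures}
\[
\D_0:=\Ha^{n-1}\rest\partial^*A-\sigma\rest S_0+\mathcal L^n\rest(A\setminus A_0),\qquad\D:=\D_0+|\xi|^2\sigma\rest S_0 .
\]
We write $\|\cdot\|$ for total mass. For $|r-1|$ small, \eqref{eq:id} and Lemma~\ref{lem:needle}(2) give
\begin{equation}\label{eq:first}
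\E\ge c_2\|\D_0\|+\int_{S_0}e\,d\sigma+\lambda\mathcal R,\qquad c_2=c_2(n)>0 .
\end{equation}
Good needles are disjoint and have $m\ge\frac12$. So for every set $X$,
\begin{equation}\label{eq:pack}
\sigma(S_0\cap X)\le2\,|\{\dist(\cdot,X)<2\}| .
\end{equation}

By Proposition~\ref{prop:rays}(1) and Kirszbraun's theorem there is a field $\Theta:\R^n\to\R^n$ with $|\Theta|\le1$, $\Lip\Theta\le C(n)$, and
\[
\Theta(z+t\theta)=\theta\qquad\text{for }z\in S_0,\ |t|\le0.9 .
\]
Almost everywhere on these segments $D\Theta=\kappa_t$. By the definition of $\D_0$,
\begin{equation}\label{eq:cal}
\frac12\int_{X\cap\partial^*A}|\nu-\Theta|^2\,d\Ha^{n-1}\le\int_{X\cap\partial^*A}(1-\Theta\cdot\nu)\,d\Ha^{n-1}\le2\D_0(X).
\end{equation}

\subsection{The mid-surface}\label{ss:mid}
The first lemma is De Giorgi's density argument, with \eqref{eq:cal} in place of minimality.

\begin{lemma}\label{lem:clear}
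There is $c_0(n)>0$ with the following property. Let $\rho\le1$, and let $E$ be $A$ or its complement. If $|E\cap B_{2\rho}|\le c_0\rho^n$, then
\[
|E\cap B_\rho|+P(A;B_\rho)\le C\rho^{-1}\D_0(B_{2\rho}).
\]
\end{lemma}

\begin{proof}
Put $f(t)=|E\cap B_t|$ and $D=\D_0(B_{2\rho})$. By \eqref{eq:cal} and the divergence theorem, for almost every $t<2\rho$,
\begin{equation}\label{eq:dg}
P(A;B_t)\le2D+Cf+f'.
\end{equation}
For small $c_0$ the isoperimetric inequality then gives $f^{1-1/n}\le C_1(D+f')$.

If $f(3\rho/2)^{1-1/n}>2C_1D$, then $(f^{1/n})'\ge1/(2nC_1)$ on $(3\rho/2,2\rho)$. This is impossible for small $c_0$. Hence $f(3\rho/2)\le CD$. Now use \eqref{eq:dg} at some $t\in(\rho,3\rho/2)$ with $f'(t)\le CD/\rho$.
\end{proof}

\begin{lemma}\label{lem:liou}
Consider a sequence of configurations with $r_k\to r$ and $\D_k(B_k(0))\to0$. Along a subsequence $A_k\to A_\infty$ in $L^1_{\rm loc}$. The set $A_\infty$ is a possibly empty union of parallel slabs of thickness $2$, separated by gaps of width at least $2r$. The fields $\Theta_k$ converge locally uniformly. Within distance $0.9$ of each plane of $\partial A_\infty$, their limit is the outer normal of that plane.
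\end{lemma}

\begin{proof}
The perimeters are locally bounded by \eqref{eq:pack}. So we may assume that $A_k\to A_\infty$, $\Theta_k\to\Theta$ and $\phi_k-\phi_k(0)\to\phi$.

By \eqref{eq:cal}, the perimeter measures converge to $(\Theta\cdot\nu)P(A_\infty;\cdot)$. By lower semicontinuity, $\nu=\Theta$ on $\partial^*A_\infty$. A set with continuous normal has $C^1$ boundary \cite[Theorem~4.11]{Giu}, so $\partial A_\infty$ is of class $C^{1,1}$. The measures $\sigma_k\rest S_{0,k}$ converge to $\Ha^{n-1}\rest\partial A_\infty$, and $\xi\to0$ in measure. Passing to the limit in \eqref{eq:trafo} gives
\begin{equation}\label{eq:limtrafo}
\int_{A_\infty}g=\int_{\partial A_\infty}\int_{-1}^0g(z+t\nu)\,dt\,d\Ha^{n-1}\qquad\text{for }g\in C_c(\R^n).
\end{equation}
Every $z\in\partial A_\infty$ is a limit of good fronts with $\xi\to0$. This gives the statement on $\Theta$, and also
\[
\phi(z+t\nu)=\phi(z)-t\qquad\text{for }-1\le t\le r .
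\]
Thus two such open segments can meet only if they have the same direction.

The inward segments lie in $\overline{A_\infty}$ by \eqref{eq:limtrafo}. So none of them contains another boundary point with the same normal, and $(z,t)\mapsto z+t\nu$ is injective on $\partial A_\infty\times(-1,0)$. By \eqref{eq:limtrafo} and the area formula, $\det(I+tD\nu)=1$ almost everywhere. Since $D\nu$ is symmetric, it vanishes.

Hence $\partial A_\infty$ consists of disjoint, and therefore parallel, hyperplanes. The inward unit segments cover $A_\infty$ exactly once, so the slabs have thickness $2$. Facing outward segments cannot overlap, so the gaps have width at least $2r$.
\end{proof}

We define the mid-surface as the ridge of a mollification of $1_A$. Fix a smooth radial probability density $\varrho$, supported in $\overline B_{5/4}$ and strictly decreasing in $|x|$ there. Put $U=\varrho*1_A$.

For the slab $\{|x_n|<1\}$ this gives an even profile $U_0(x_n)$, decreasing in $|x_n|$, with $U_0''(0)<0$ and $2U_0(3/2)<U_0(0)$. So we can fix $\tau_1>0$ with the following property. For every union of slabs as in Lemma~\ref{lem:liou}, the set $\{U\ge U_0(0)-2\tau_1\}$ lies within $\frac14$ of the mid-planes, and $\partial_n^2U<0$ on it.

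Let $\Sigma$ be the set of points at which $U>U_0(0)-\tau_1$, the lowest eigenvalue of $D^2U$ is simple, and its eigenvector is orthogonal to $\nabla U$. For $0<\tau\le\tau_0$, where $\tau_0\le\frac1{100}$ is a small constant, put
\[
d:=\dist(\cdot,\Sigma),\qquad S_1:=\{z\in S_0:|d(z)-1|<\tau\},\qquad\vartheta:=|\theta-\nabla d|\ \text{ on }S_1,
\]
and let $\alpha=1/(n+2)$.

\begin{proposition}\label{prop:local}
There are $R\ge200$, $\eta\in(0,1)$ and $C$, depending on $n$ and $\tau$, such that the following holds whenever $D:=\D(B_R(x))\le\eta$. Write $B=B_{10}(x)$.
\begin{enumerate}
\item[(a)] In $B_{20}(x)$, the set $\Sigma$ is a union of smooth graphs with $|\II|+|\nabla\II|\le C\sqrt D$. Each $y\in\Sigma\cap B_{15}(x)$ is the unique nearest point of $\Sigma$ to $y+t\n$ for $|t|\le1+r-\tau$.
\item[(b)] $P(A;B\setminus S_1)+\big|B\cap(A\triangle\{d<1\})\cap\{|d-1|\ge\tau\}\big|\le C\,\D_0(B_R(x))$.
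\item[(c)] $\vartheta\le\min\{\tau,CD^\alpha\}$ on $B\cap S_1$, and
\[
\int_{B\cap S_1}\vartheta^2\,d\sigma+\int_{B\cap\{1/4<d<3/4\}}|\Theta-\nabla d|^2\le CD .
\]
\item[(d)] $|B\cap(A\triangle\{d<1\})|+\int_{B\cap S_1}|d-1|\,d\sigma\le C\sqrt D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the statement fails with $x=0$, $R=C=k$ and $\eta=1/k$, for all large $k$. Pass to the subsequence of Lemma~\ref{lem:liou}. We prove (a)--(d) for large $k$ with $C$ independent of $k$, which is a contradiction. We drop the index $k$.

\emph{Step 1: away from the interfaces.} Apply Lemma~\ref{lem:clear} to a finite cover by balls of radius $\tau/8$. In $B_{150}$, outside the $\tau/2$-neighbourhood of $\partial A_\infty$, the perimeter of $A$ and the volume of $A\triangle A_\infty$ are then $O(\D_0(B_R))$.

Fix a slab of $A_\infty$ that meets $B_{25}$. Choose coordinates in which it is $\{|x_n|<1\}$, with the origin at the projection of $x$. Let $Z=\{|x'|<\rho,\ |x_n|<2\}$ and $Z^\pm=Z\cap\{\pm x_n>0\}$. We start with $\rho=60$, and decrease $\rho$ by $5$ whenever a lateral margin is needed. This happens at most six times.

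Let $S^\pm$ be the set of good fronts in $Z$ within $2\tau$ of $\{x_n=\pm1\}$. On $S^\pm$ we have $\theta\to\pm e_n$ uniformly. Up to measure $O(D)$, the sets $S^\pm$ make up $\partial^*A\cap Z$, and their needles make up $A\cap Z$.

\emph{Step 2: each leaflet is flat.} Let $L^\pm=Z\cap\{\frac15<\pm x_n<\frac45\}$. Up to volume $O(D)$, this layer is covered by needles from $S^\pm$, and on these $|D\Theta|\le2|\kappa|$. Hence $\int_{L^\pm}|D\Theta|^2\le CD$. By Poincar\'e's inequality there are unit vectors $e^\pm\to\pm e_n$ with
\[
\int_{L^\pm}|\Theta-e^\pm|^2\le CD,\qquad\sup_{L^\pm}|\Theta-e^\pm|\le CD^\alpha .
\]
The second bound follows from the first because $\Theta$ is Lipschitz. Every needle from $S^\pm$ crosses $L^\pm$. Using also \eqref{eq:cal}, we get
\begin{equation}\label{eq:flat}
\int_{S^\pm}|\theta-e^\pm|^2d\sigma+\int_{Z^\pm\cap\partial^*A}|\nu-e^\pm|^2d\Ha^{n-1}\le CD,\qquad\sup_{S^\pm}|\theta-e^\pm|\le CD^\alpha .
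\end{equation}

\emph{Step 3: the leaflets are parallel.} Rotate the coordinates, by an angle that tends to zero, so that $e^+=e_n$. Put $a=|e^-+e_n|$, so that $a\to0$. Write $O_*$ for $O(\sqrt D+a^2)$.

Let $f(x')$ be smooth and supported in $\{|x'|<\rho\}$. Let $\psi$ be a cutoff supported in $\pm(\frac12,\frac32)$ and equal to $1$ near $\pm1$. Apply the divergence theorem to $f\psi(x_n)e_n$. By Step~1 and \eqref{eq:flat},
\[
\int_{S^\pm}f\,d\sigma=\int f\,dx'+O_* .
\]
In \eqref{eq:trafo} we may replace $\theta$, $\ell$, $j$ by $e^\pm$, $1$, $1$, at a cost $O(\sqrt D)$. Applying the last formula to translates of $f$ then gives
\begin{equation}\label{eq:thick}
\int_{A\cap Z}f\,dx=2\int f\,dx'+O_* .
\end{equation}
Take $f=\partial_ig$, where $i<n$ and $\int g\,dx'=1$. Then
\[
e^-_i+O_*=\int_{Z\cap\partial^*A}g\,\nu_i\,d\Ha^{n-1}=\int_{A\cap Z}\partial_ig\,dx=O_* .
\]
So $a\le C(\sqrt D+a^2)$, and therefore $a\le C\sqrt D$.

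\emph{Step 4: the slab.} By \eqref{eq:flat}, the functions $x'\mapsto\int_0^21_A(x',\pm t)\,dt$ have total variation $O(\sqrt D)$. So they are within $C\sqrt D$ of constants $a^\pm$ in $L^1$.

The part of $\partial^*A\cap Z^\pm$ where $\pm\nu_n\le0$ has measure $O(D)$. On almost every vertical segment of $Z^\pm$ that misses this part, $A$ is an interval starting at $x_n=0$. Hence in $Z$ the set $A$ differs from $\{-a^-<x_n<a^+\}$ by volume $O(\sqrt D)$. By \eqref{eq:thick}, $a^++a^-=2+O(\sqrt D)$. After a translation that tends to zero,
\[
\big|Z\cap(A\triangle\{|x_n|<1\})\big|\le C\sqrt D .
\]
The divergence theorem for $f\psi(x_n)|x_n\mp1|e_n$, with a cutoff $f$, now gives $\int_{S^\pm}|z_n\mp1|\,d\sigma\le C\sqrt D$.

\emph{Step 5: the ridge.} By Step~4, $U$ is within $C\sqrt D$ of $U_0(x_n)$ in $C^6(Z\cap\{|x_n|<\frac12\})$. By the implicit function theorem, $\Sigma$ is there the graph of a function with $C^4$ norm $O(\sqrt D)$. Since $U\to\varrho*1_{A_\infty}$ locally uniformly, $\Sigma$ has no points in $B_{20}$ other than those on these graphs.

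The distances between different graphs are at least $2+2r-o(1)$, so (a) holds. Step~1 gives (b). Near each graph, on either side of it, $d=|x_n|+O(\sqrt D)$ and $\nabla d=\pm e_n+O(\sqrt D)$. So Steps~2 and~3 give (c), and Steps~1 and~4 give (d).
\end{proof}

We now make these estimates global. Put
\begin{gather*}
D(x)=\D(B_R(x)),\qquad\bar D(x)=\D(B_{2R}(x)),\\
G=\{D\le\eta\},\qquad X_a=\{\dist(\cdot,\R^n\setminus G)<a\}.
\end{gather*}
If $x\notin G$, then $\bar D>\eta$ on $B_R(x)$. Fubini's theorem therefore gives
\begin{equation}\label{eq:fub}
\int_GD^{1+\alpha}dx+|X_{30}|\le C\int\min\{1,\bar D\}^\alpha\,d\D\le C\|\D\| .
\end{equation}

Let $\zeta$ be a smooth cutoff with bounded derivatives, equal to $0$ on $X_5$ and to $1$ outside $X_{10}$. By (a), $\Sigma\cap G\cap X_{10}$ has area at most $C|X_{11}|$. By Sard's theorem and the coarea formula we can choose $t\in(0,1)$ so that
\[
\Sigma':=\Sigma\cap\{\zeta\ge t\}
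\]
is a compact smooth hypersurface with $\Ha^{n-2}(\partial\Sigma')\le C|X_{11}|$. Let $\mathbf T=\{y+t'\n:y\in\Sigma',\ |t'|<1\}$. It agrees with $\{d<1\}$ outside $X_{11}$. Put $S_2=S_1\setminus X_{15}$.

Integrate the estimates of Proposition~\ref{prop:local} over $x\in G$, and use \eqref{eq:pack} and \eqref{eq:fub} inside $X_{30}$. This gives
\begin{gather}
\Ha^{n-2}(\partial\Sigma')+\int_{\Sigma'}|\II|^2+\int_{S_2}\vartheta^2d\sigma+\int_{\{\zeta>0,\ 1/4<d<3/4\}}|\Theta-\nabla d|^2\le C\|\D\|,\label{eq:G1}\\
\sigma(S_0\setminus S_2)+\big|\mathbf T\cap\{\tfrac14<d<\tfrac34\}\setminus A_2\big|\le C\big(\|\D_0\|+|X_{30}|\big),\label{eq:G2}
\end{gather}
where $A_2$ is the union of the needles from $S_2$.

If $x\in G$ and $d(x)<3$, then $|A\cap B_5(x)|\ge c$ by (d), after decreasing $\eta$ if necessary. So these points $x$ have total volume at most $C|A|$. Use (d) and the Cauchy--Schwarz inequality for them, and (b) for the other points of $G$. We obtain
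\begin{equation}\label{eq:G3}
|A\triangle\mathbf T|+\int_{S_2}|d-1|\,d\sigma\le C\big(\sqrt{|A|\,\|\D\|}+\|\D\|\big),\qquad\Ha^{n-1}(\Sigma')\le C|A| .
\end{equation}

Finally, let $z\in S_2$. Let $f(t)$ be the signed distance from $z+t\theta$ to the sheet of $\Sigma$ nearest to $z$, with $f(0)=d(z)$. We also write $d$ for this signed distance. Since $D^2d\,\nabla d=0$, the vector $\theta-\nabla d$ solves a linear differential equation along the ray, and so it remains $O(\vartheta)$. With $\Pi=\sup_{\Sigma\cap B_3(z)}|\II|$, it follows that
\begin{equation}\label{eq:f}
f'=1-\tfrac12|\theta-\nabla d|^2=1+O(\vartheta^2),\qquad f''=O(\Pi\vartheta^2).
\end{equation}
In particular $|f(-\ell)|<\frac1{10}$, and the needle crosses the layer $\{\frac14<d<\frac34\}$ exactly once.

\subsection{Cancellation of the spontaneous curvature}
Take $\tau=\tau_0$, and define on $S_0$
\[
\omega:=\min\{1,\ |\xi|+|d-1|+\bar D^\alpha\}.
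\]

\begin{proposition}\label{prop:tube}
There is $C_0=C_0(n)$ such that
\[
\Big|\int_{S_0}N\,d\sigma\Big|\le C_0\Big(\|\D_0\|+\int_{S_0}\omega\,|\xi|^2\,d\sigma\Big).
\]
\end{proposition}

\begin{proof}
Call a quantity \emph{admissible} if it obeys a bound of this form. By \eqref{eq:fub}, both $\int_GD^{1+\alpha}$ and $|X_{30}|$ are admissible. Hence so is the right side of \eqref{eq:G2}. By Proposition~\ref{prop:local}(a) and (c), so is
\begin{equation}\label{eq:cubic}
\int_{\Sigma'}|\II|^4+\int_{S_2}(\vartheta^3+\Pi^3)\,d\sigma\le C\int_GD^{1+\alpha}dx .
\end{equation}

Fix $\chi\in C_c^\infty((\frac14,\frac34))$ with $\int\chi=1$ and $\int t\chi(t)\,dt=0$. We evaluate $\mathcal I:=\int_{\mathbf T}\chi'(d)\,dx$ in two ways.

In normal coordinates, the two sides of $\Sigma'$ have Jacobians that add up to
\[
\det(I+t\II)+\det(I-t\II)=2+2Kt^2+O(|\II|^4).
\]
Since $\int\chi'=\int t^2\chi'=0$, we get $|\mathcal I|\le C\int_{\Sigma'}|\II|^4$. So $\mathcal I$ is admissible.

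By \eqref{eq:trafo} and \eqref{eq:G2}, $\mathcal I$ equals $\int_{S_2}\int_{-\ell}^0\chi'(f)\,j\,dt\,d\sigma$ up to an admissible error. On each needle we integrate by parts and use \eqref{eq:f}:
\[
\int_{-\ell}^0\chi'(f)\,j\,dt=-\int_{-\ell}^0\chi(f)\Big(\frac j{f'}\Big)'dt=-\int\chi(t)\,j'\big(t-d(z)\big)\,dt+O\big(\vartheta^2(|\kappa|+\Pi)\big).
\]
Now $j''=O(|\kappa|^2)$ and $j'''=O(|\kappa|^3)$. By the two moment conditions on $\chi$, the last integral equals
\[
j'(-d(z))+O(|\kappa|^3)=N+O\big(|\kappa|^2|\ell-d(z)|+|\kappa|^3\big).
\]
Since $|\ell-1|\le C|\xi|$, Young's inequality gives
\[
\int_{-\ell}^0\chi'(f)\,j\,dt=-N+O\big(\vartheta^3+\Pi^3+\omega|\xi|^2\big).
\]
By \eqref{eq:cubic}, $\int_{S_2}N\,d\sigma$ is admissible. As $N$ is bounded on $S_0$, \eqref{eq:G2} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The constant $C_0$ does not depend on $r$. Choose $\delta\le\eta_0$ so small that \eqref{eq:first} holds for $|r-1|\le\delta$, and that $C_0\delta/3\le\min\{c_2/2,\,c_1/4\}$. Insert Lemma~\ref{lem:needle}(1) and Proposition~\ref{prop:tube} into \eqref{eq:first}. This gives
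\begin{equation}\label{eq:key}
\E\ge\frac{c_2}2\|\D_0\|+\int_{S_0}Wq\,d\sigma+\lambda\mathcal R,\qquad W:=\max\{\tfrac12,\,1-C\omega\}.
\end{equation}
In particular $\E\ge c(\|\D\|+\mathcal R)\ge0$. The remaining statements follow from \eqref{eq:G1}, \eqref{eq:G3} and \eqref{eq:scale}, with $\Sigma_\eps=\eps\Sigma'$.
\end{proof}

\subsection{Compactness and proof of the lim-inf estimate}\label{ss:liminf}
We prove Theorem~\ref{thm:B}(1). By \eqref{eq:key},
\[
\|\D\|+\mathcal R=O(\eps^{3-n}),\qquad\sigma(S_0)\le2|A|=O(\eps^{1-n}).
\]
The surfaces $\Sigma_\eps$ lie in a fixed ball. They have bounded area, bounded $\int|\II|^2$, and boundary measure $O(\eps)$. Let $V$ be the limit of a subsequence given by Theorem~\ref{thm:man}.

By \eqref{eq:G3} and normal coordinates, $u_\eps\to2\mu_V$, and so $2\mu_V(\R^n)=M$. Since $d_1(u_\eps,v_\eps)=O(\eps)$, the densities $v_\eps$ have the same limit.

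\begin{lemma}\label{lem:weak}
Let $g(x,\n)$ and $\Phi(x,\n)$ be smooth and compactly supported. Suppose that $g$ is even in $\n$, and that $\Phi$ is a symmetric matrix, odd in $\n$, with $\Phi\,\n=0$. Then
\[
\eps^{n-1}\!\int_{S_2}g(\eps z,\theta)\,d\sigma\to2\int g\,dV,\qquad\eps^{n-2}\!\int_{S_2}\kappa:\Phi(\eps z,\theta)\,d\sigma\to2\int\II:\Phi\,dV .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be as above, and write $\hat\Phi=\Phi(\eps x,\nabla d)$. Along a needle from $S_2$, within the support of $\chi(d)$, we have
\[
\hat\Phi=\Phi(\eps z,\theta)+O(\eps+\vartheta),\qquad D\Theta=\kappa+O(|\kappa|^2),\qquad j=1+O(|\kappa|).
\]
Also $\int\chi(f)\,dt=1+O(\vartheta^2)$. By \eqref{eq:G1} and \eqref{eq:G2},
\[
\int\zeta\chi(d)\,D\Theta:\hat\Phi\,dx=\int_{S_2}\kappa:\Phi(\eps z,\theta)\,d\sigma+O(\eps^{3-n}).
\]
In normal coordinates,
\[
\int\zeta\chi(d)\,D^2d:\hat\Phi\,dx=2\int_{\Sigma'}\II:\Phi(\eps y,\n)\,d\Ha^{n-1}+O(\eps^{3-n}).
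\]
Subtract these identities and integrate by parts. The term containing $\chi'$ vanishes, because $\hat\Phi\nabla d=0$. The difference of the left sides is therefore bounded by
\[
C\int_{\{\zeta>0,\ 1/4<d<3/4\}}|\Theta-\nabla d|\,\big(\eps+|D^2d|+|\nabla\zeta|\big)\,dx=O(\eps^{3-n}).
\]
Multiplying by $\eps^{n-2}$ gives the second limit. The first follows from the same two evaluations of $\int\zeta\chi(d)\,g(\eps x,\nabla d)\,dx$.
\end{proof}

By \eqref{eq:pack} and Fubini's theorem, $\int_{S_0}\bar D\,d\sigma\le C\|\D\|$. Together with \eqref{eq:G3} and H\"older's inequality, this shows that $\eps^{n-1}\int_{S_2}\omega\,d\sigma\to0$. Thus $W\to1$ in measure.

Let $Q(\cdot,\cdot)$ be the bilinear form of $Q$. For $\Phi$ as in the lemma,
\[
q\ge Q(\kappa)\ge2\eps\,Q(\kappa,\Phi)-\eps^2Q(\Phi).
\]
Here $Q(\kappa,\Phi)=\kappa:\tilde\Phi$, where
\[
\tilde\Phi=\Big(\frac r4-\frac\beta2\Big)(\tr\Phi)(I-\n\otimes\n)+\frac\beta2\Phi
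\]
is again of the type allowed in the lemma. Insert this into \eqref{eq:key}. Since $\eps^{n-3}\int_{S_2}|\kappa|^2d\sigma$ is bounded, the factor $W$ can be dropped in the limit, and
\[
\liminf\G_\eps(u_\eps,v_\eps)\ge2\int\big(2Q(\II,\Phi)-Q(\Phi)\big)\,dV .
\]
Letting $\Phi\to\II$ in $L^2(V)$ proves the lim-inf estimate. \qed

\section{The limsup estimate}\label{sec:up}

We prove Theorem~\ref{thm:B}(2) by adapting the construction of \cite{PR,LPR}. At unit scale the surface is $\Sigma/\eps$. It has $\II=O(\eps)$ and $\nabla\II=O(\eps^2)$. Let $J_\pm(t)=\det(I\pm t\II)$, and define $\ell_\pm$ by
\[
(1+r)\int_0^{\ell_\pm}J_\pm\,dt=\int_0^{1+r}J_\pm\,dt .
\]
On the normal segment $y\pm t\n$, put tails in $0<t<\ell_\pm$ and heads in $\ell_\pm<t<1+r$. The masses balance on each segment, and we transport monotonically along it.

Each half of the tail segment then has the data of a needle, with
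\[
j(t)=\frac{J_\pm(\ell_\pm+t)}{J_\pm(\ell_\pm)},\qquad d\sigma=J_\pm(\ell_\pm)\,d\Ha^{n-1}(y),\qquad\kappa=\pm\II+O(\eps^2).
\]
With $H=\tr\II$, one computes
\[
\ell_\pm=1\pm\tfrac r2H+O(\eps^2),\qquad m_\pm=1\pm\tfrac{r-1}2H+O(\eps^2),\qquad\nabla\ell_\pm=O(\eps^2).
\]
So $q=Q(\II)+O(\eps^3)$, and the area of the interface is $(1+O(\eps^4))\,d\sigma$. Moreover $N\,d\sigma=\pm H\,d\Ha^{n-1}$, and these terms cancel between the two sides. Lemma~\ref{lem:needle}(1) gives
\[
\E\le\int_{\Sigma/\eps}\big(2Q(\II)+O(\eps^3)\big)\,d\Ha^{n-1}=\eps^{3-n}\big(\W_r(\Sigma)+O(\eps)\big).
\]
After scaling back, the mass is $M+O(\eps^2)$. It depends continuously on dilations of $\Sigma$, so a dilation by a factor $1+O(\eps^2)$ makes it equal to $M$. This affects neither the estimate nor the limit of $u_\eps$. \qed

\section{Other shapes and other springs}\label{sec:other}

\subsection{Proof of Theorem~\ref{thm:C}}
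(1) For $r>16/9$ use long cylinders and \eqref{eq:ek}. For $r<\frac12(\sqrt{21}-3)$ we have $\beta<0$. In every genus $g$ there is a smooth closed embedded surface with $\int H^2<32\pi$ \cite{Kus}. By the Gauss--Bonnet theorem it has $\W_r<16\pi r+8\pi|\beta|(1-g)$, which is negative for large $g$. Now apply Theorem~\ref{thm:B}(2).

(2) On any needle $\sqrt j$ is concave in $t$, since it is the geometric mean of two affine functions. As $\frac d{ds}j^{3/2}=3\frac d{dt}\sqrt j$, the function $j^{3/2}$ is concave in $s$. Hence $j^{3/2}\le1+\frac32Hs$. Positivity of $j$ on $(-m,rm)$ shows that $a:=\frac32Hm$ lies in $[-1/r,1]$. By \eqref{eq:w}, $w\ge m^2\varphi(a)$, where
\[
\varphi(a)=\int_0^1\!\int_{-s}^{rs}(1+ay)^{-2/3}dy\,ds=\frac9{4a^2}\Big(\frac{(1+ra)^{4/3}-1}r+(1-a)^{4/3}-1\Big).
\]
The first expression shows that $\varphi$ is strictly convex. With $b=(1+r)^{1/3}$, the second gives
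\[
4\lambda\varphi(1)=e_3^2,\qquad\varphi'(1)=3b-\frac{9b^3}{2(b^2+b+1)} .
\]
Thus $\varphi'(1)\le0$ exactly when $b\ge1+\sqrt3$, that is, when $r\ge9+6\sqrt3$. In this case
\[
1+\lambda w\ge1+\tfrac14e_3^2m^2\ge e_3m,
\]
and \eqref{eq:id} gives $P(A)+\lambda d_1\ge e_3|A|$. Disjoint micelles attain this bound, by Section~\ref{sec:heur}.

Conversely, suppose that equality holds. Then $\mathcal R=0$ and $\theta=\nu$ almost everywhere on $\partial^*A$. On almost every needle $a=1$, $m=2/e_3$, and $\sqrt j$ is affine. So $j=(1+t/\rho)^2$ and $\ell=\rho$, where $\rho=6/e_3$, and $h$ is constant.

By Proposition~\ref{prop:rays}(1), $\nu$ is Lipschitz, so $\partial A$ is of class $C^{1,1}$. By \eqref{eq:trafo} and the area formula, $D\nu=\rho^{-1}I$ on the tangent planes. Hence $z-\rho\nu$ is locally constant on $\partial A$, and $A$ is a union of balls of radius $\rho$. Since $\mathcal R=0$, Lemma~\ref{lem:slack} places the heads in the concentric shells. \qed

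\subsection{Proof of Theorem~\ref{thm:D}}
Let $\Gamma$ be an optimal plan for $d_p$ at unit scale. Put
\[
\psi(t)=\frac{t^p}p-t+1-\frac1p,\qquad\Delta(x,y)=|x-y|-\phi(x)+\phi(y)\ge0 .
\]
Then $\psi(t)\ge c\min\{1,(t-1)^2\}$ and $\psi''(1)=p-1$. The excess energy of the $p$-model equals
\begin{equation}\label{eq:split}
\E+\int\psi(|x-y|)\,d\Gamma+\int\Delta\,d\Gamma .
\end{equation}

For the upper bound we use the construction of Section~\ref{sec:up}. By \eqref{eq:te}, the displacement $\te(s)-\te(s-m)$ equals $1\mp H(s-\frac12)+O(\eps^2)$ for $0<s<m$. So $\psi$ adds $\frac{p-1}{24}H^2$ for each leaflet, as required.

For the lower bound, all three terms in \eqref{eq:split} are nonnegative and $O(\eps^{3-n})$. So Theorem~\ref{thm:B}(1) applies, and it remains to prove that
\begin{equation}\label{eq:var}
\liminf\eps^{n-3}\int\psi\,d\Gamma\ge\frac{p-1}{12}\int H^2\,d\mu_V .
\end{equation}

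\emph{A test function.} Use Section~\ref{ss:mid} with a small $\tau$; constants may now depend on $\tau$. This changes $\Sigma'$ only by area $O(\|\D\|)$, so Lemma~\ref{lem:weak} holds with the same $V$. Let $\chi\in C_c^\infty((1+10\tau,2-10\tau))$ and $Y\in C_c^\infty(\R^n;\R^n)$. Put
\[
b=Y(\eps x)\cdot\nabla d,\qquad\Psi=\zeta\,b\,\chi(d),\qquad x^*=x+\nabla d(x).
\]
By Proposition~\ref{prop:local}(a), $\Psi$ is uniformly bounded in $C^2$.

Call a needle \emph{regular} if its front lies in $S_2$ and $|\ell-1|,|h-1|<\tau$. For $x$ on a regular needle,
\begin{equation}\label{eq:gradPsi}
\nabla\Psi(x^*)=b(x)\,\chi'(d(x)+1)\,\nabla d(x)+O\big(\eps+\sqrt{D(z)}\big).
\end{equation}
Let $\Omega$ be the set of pairs $(x,y)$ with $x$ on a regular needle and $\big||x-y|-1\big|<\tau$. Its complement has $\Gamma$-measure $O(\eps^{3-n})$. We evaluate
\[
\mathcal I:=\int_\Omega\big(\Psi(y)-\Psi(x^*)\big)\,d\Gamma
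\]
in two ways.

\emph{Along the plan.} If $d(x)<5\tau$, then $\Psi(y)$, $\Psi(x^*)$ and $\chi'(d(x)+1)$ all vanish. Otherwise $x-2\tau\theta$ lies on the same needle, by \eqref{eq:f}. Since $\phi$ is $1$-Lipschitz,
\[
\Delta\ge|y-x|+2\tau-|y-x+2\tau\theta|\ge c\,\Big|\frac{y-x}{|y-x|}-\theta\Big|^2 .
\]
It follows that
\[
|y-x^*|^2\le C(\psi+\Delta+\vartheta^2),\qquad(y-x^*)\cdot\nabla d(x)=|y-x|-1+O(\Delta+\vartheta^2).
\]
Taylor's formula at $x^*$ and \eqref{eq:gradPsi} give
\begin{equation}\label{eq:I1}
\mathcal I=\int_\Omega b(x)\,\chi'(d(x)+1)\,(|y-x|-1)\,d\Gamma+O(\eps^{3-n}).
\end{equation}

\emph{Along the needles.} The marginals of $\Gamma$ are $u$ and $v$, and $\mathcal R=O(\eps^{3-n})$. By \eqref{eq:trafo} and Lemma~\ref{lem:slack}, $\mathcal I$ equals, up to $O(\eps^{3-n})$, the integral over the regular fronts of
\[
\int_0^h\Psi(z+t\theta)\,j\,dt-\int_{-\ell}^0\Psi\big((z+t\theta)^*\big)\,j\,dt .
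\]
By \eqref{eq:gradPsi} and \eqref{eq:f}, $\Psi(x^*)=\Psi(x+\theta)+O(\vartheta^2+\eps^2+D)$ on the needle; both values vanish where $d(x)<5\tau$. On $[-\tau,1+\tau]$, the function $t\mapsto\Psi(z+t\theta)$ is supported in $(5\tau,1-5\tau)$. It equals $(Y(\eps z)\cdot\theta)\,\chi(d(z)+t)+O(\eps+\vartheta)$. Since $j(t)-j(t-1)=\tr\kappa+O(|\kappa|^2)$, the difference above is
\[
(Y(\eps z)\cdot\theta)\,\tr\kappa\int\chi+O\big(|\kappa|^2+\vartheta^2+\eps^2+D\big).
\]
Lemma~\ref{lem:weak}, with $\Phi=(Y\cdot\n)(I-\n\otimes\n)$, yields
\begin{equation}\label{eq:I2}
\eps^{n-2}\mathcal I\to2\int\chi\ \int(Y\cdot\n)H\,d\mu_V .
\end{equation}

\emph{Conclusion.} By \eqref{eq:G3} and normal coordinates,
\[
\eps^{n-1}\int_\Omega b^2\chi'(d+1)^2\,d\Gamma\to2\int(\chi')^2\int(Y\cdot\n)^2\,d\mu_V .
\]
On $\Omega$ we have $\psi\ge\frac{p-1}2(1-C_p\tau)(|y-x|-1)^2$, and
\[
(|y-x|-1)^2\ge2\eps\,b\chi'(d+1)\,(|y-x|-1)-\eps^2b^2\chi'(d+1)^2 .
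\]
Insert \eqref{eq:I1} and \eqref{eq:I2}, and optimize over $Y$. The left side of \eqref{eq:var} is then at least
\[
(p-1)(1-C_p\tau)\,\frac{(\int\chi)^2}{\int(\chi')^2}\int H^2\,d\mu_V .
\]
As $\tau\to0$ we may let $\chi$ approach $(t-1)(2-t)$ in $H^1_0(1,2)$. For this function the quotient equals $\frac1{12}$, which proves \eqref{eq:var}. \qed

\section{Discussion}\label{sec:disc}

\subsection{The geometric basis for stability}
For $r=1$, bilayers are stable because the cost of a single ray is convex. For $r\ne1$ a second mechanism is needed: the tails have to fill space. Apart from Lemma~\ref{lem:slack}, the only interaction between the leaflets that enters Proposition~\ref{prop:tube} is that their needles fill the two sides of one surface.

The cancellation takes place at the back ends of the needles, not at the interface. Moving the linear term from the interface to the back ends is what produces the contribution $\frac{1-r}3\cdot2K$ to $Q$. This agrees with the picture in the physics literature, where the spontaneous curvature of the leaflets shifts the Gaussian modulus of the bilayer. In the present model that modulus changes sign at $r=\frac12(\sqrt{21}-3)$.

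\subsection{Generalizations}
Several questions remain open here.
\begin{itemize}
\item The constant $\delta$ comes from a compactness argument and is not explicit. For $n=3$, Theorem~\ref{thm:C} confines the bilayer regime to $[\frac12(\sqrt{21}-3),\frac{16}9]$, but we do not know its endpoints.
\item We do not prove that cylinders are optimal for any $r$, nor that the threshold $9+6\sqrt3$ is sharp.
\item Recovery sequences are constructed only for smooth embedded limits.
\item We have not treated $p>1$ and $r\ne1$ simultaneously.
\end{itemize}

\end{document}
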